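\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dd}{dd}
\DeclareMathOperator{\tow}{tow}

\title[The polynomial Szemer\'edi theorem in function fields]{Reasonable bounds in the polynomial Szemer\'edi theorem over function fields}
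\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper addresses a problem of Peluse, who asked for reasonable bounds in the polynomial Szemer\'edi theorem over function fields. Let $P_1,\dots,P_m$ be distinct nonzero polynomials over $\F_q[t]$ with zero constant term and degree less than the characteristic $p$. We prove that a set of elements of $\F_q[t]$ of degree less than $N$ with no nontrivial progression $x,x+P_1(y),\dots,x+P_m(y)$ has density $O((\log\log q^N)^{-c})$. No independence or homogeneity is assumed.

The same bound holds in every degree when the exponents occurring in the $P_i$ are prime to $p$. It is valid over the ring of integers of any global function field and over finite fields of characteristic $p$. Without the condition on exponents, the problem over $\F_p[t]$ contains the multidimensional corners problem. Over finite fields we remove the condition at the price of a tower-type bound.
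\end{abstract}

\maketitle

\section{Introduction}

The results of this paper draw on the arithmetic of function fields and on higher order Fourier analysis. They are motivated by the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl96}: if $P_1,\dots,P_m$ are integer polynomials vanishing at $0$, then every set of integers of positive density contains a configuration
\begin{equation}\label{eq:prog}
x,\ x+P_1(y),\ \dots,\ x+P_m(y)
\end{equation}
with $y\ne0$. Bergelson, Leibman, and McCutcheon \cite{blm} extended the theorem to countable integral domains and to large finite fields. Both proofs are ergodic and give no bounds. Gowers \cite[Problem 11.4]{gowers-sparse} asked for bounds over the integers, and Peluse \cite[Problem 3.14]{survey} asked for reasonable bounds over function fields. Here a bound is \emph{reasonable} if it involves a fixed number of iterated logarithms.

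We make three contributions.

First, we solve Peluse's problem for every progression whose degree is smaller than the characteristic. The bound has the same shape as Gowers's bound in Szemer\'edi's theorem \cite{gowers}.

Second, we obtain this bound in every characteristic and every degree for separable polynomials, both in rings of integers of global function fields and in finite fields. For this we use an idea of Ackelsberg and Bergelson \cite[Lemma 9.1]{ab}. To estimate a character sum of high degree, they reduce to separable monomials, take differences only along a subgroup of $p^e$th powers so that additive polynomials become linear, and count the zeros of the polynomial that results. We carry this device over from character sums to progressions of any length.

Finally, we give an effective bound, of tower type, for all polynomial progressions in finite fields of a fixed characteristic. Inseparable progressions over $\F_p[t]$ are not covered by our results; they include corners of arbitrarily large dimension (Example \ref{eg:corners}).

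Section \ref{sec:conv} fixes terminology. The main theorems are stated and compared with earlier work in Section \ref{sec:results}. Section \ref{sec:free} introduces the ring in which the argument takes place. The tools are developed in Sections \ref{sec:box}--\ref{sec:partition}, and the theorems are proved in Sections \ref{sec:sep} and \ref{sec:all}. We close with two questions in Section \ref{sec:open}.

\section{Conventions on separability and on constants}\label{sec:conv}

Fix a prime $p$ and integers $m,d\ge1$. Let $B$ be an integral domain of characteristic $p$. A \emph{family} over $B$ consists of distinct polynomials $P_0=0,P_1,\dots,P_m\in B[y]$ of degree at most $d$ with zero constant term. A progression \eqref{eq:prog} is \emph{nontrivial} if its $m+1$ terms are distinct.

As in \cite{bl16,ab}, the family is \emph{separable} if every exponent of $y$ occurring in it is prime to $p$. This is not the meaning of the word in field theory. Every family with $d<p$ is separable.

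The letters $C,c$ denote positive constants that depend only on $p,m,d$ and may change from line to line. In a statement involving a number $s$ or $k$ of variables or subgroups, they may depend on that number too. Logarithms and exponentials are in base $2$. For $0<\eps\le1$, we write $L(\eps)$ for any quantity of the form $\exp(C\log^C(2/\eps))$. Note that $L(\eps)^C$ and $L(1/L(\eps))$ are bounded by quantities of the same form.

\section{Polynomial progressions in function fields and finite fields}\label{sec:results}

We first recall what is known. For $m=1$ there are power savings in $\F_q[t]$, due to Green \cite{green} and extended in \cite{ls,blw}. In finite fields, power savings are known for linearly independent polynomials in large characteristic \cite{peluse-ff}, and under an equidistribution hypothesis that replaces independence in low characteristic \cite{ab-low}. Altman and Sawhney \cite{as} treat the class of transferable patterns in prime fields. Over the integers, the known cases include homogeneous families \cite{prendiville}, families of distinct degrees \cite{pp,peluse-z}, multiples of one polynomial \cite{as}, and the pattern $x,x+y,x+2y,x+y^3$ \cite{bgs}. The power savings are much stronger than our bounds where they apply. However, each of these results restricts the algebraic relations among the terms of the progression. To our knowledge, no bound of any kind has been published for general progressions in fixed characteristic, even when $d<p$.

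Let $K$ be a finite extension of $\F_q(t)$, where $q$ is a power of $p$, and let $\mO_K$ be the integral closure of $\F_q[t]$ in $K$. Fix a basis of $\mO_K$ over $\F_q[t]$, and let $\Omega_N$ be the set of elements all of whose coordinates have degree less than $N$.

\begin{theorem}\label{thm:main}
Let $P_0,\dots,P_m$ be a separable family over $\mO_K$, and let $N\ge2$. If $A\subseteq\Omega_N$ contains no nontrivial progression \eqref{eq:prog} with $y\in\mO_K$, then
\[
|A|\ll\frac{|\Omega_N|}{(\log\log|\Omega_N|)^c}.
\]
The implied constant depends on $K$, the basis, and the family, while $c$ depends only on $p,m,d$.
\end{theorem}

In finite fields the estimate is uniform in the coefficients and comes with a count.

\begin{theorem}\label{thm:ff}
Let $q\ge4$ be a power of $p$, and let $P_0,\dots,P_m$ be a separable family over $\F_q$. If $A\subseteq\F_q$ has density $\delta>0$, then \eqref{eq:prog} lies in $A$ for at least $q^2/\exp\exp((2/\delta)^C)$ pairs $(x,y)\in\F_q^2$. In particular, if $A$ contains no nontrivial progression, then $|A|\le Cq(\log\log q)^{-c}$.
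\end{theorem}

\begin{example}
For every odd $p$, both theorems apply to $x,x+y,x+2y,x+y^2$. This pattern is not transferable \cite{as}, and it is singled out in \cite{bgs} as being beyond the reach of transference and degree lowering over the integers. For $p=2$, the theorems apply to $x,x+y,x+y^3,x+y+y^3$.
\end{example}

The next example explains the role of separability in Theorem \ref{thm:main}.

\begin{example}\label{eg:corners}
Let $\mO_K=\F_p[t]$, let $m$ be a power of $p$, and let $P_i(y)=t^{i-1}y^m$ for $1\le i\le m$. The map $(x_1,\dots,x_m)\mapsto\sum_it^{i-1}x_i^m$ is a group isomorphism from $\Omega_N^m$ to $\Omega_{mN}$. It identifies the corners $\mathbf x,\mathbf x+y\mathbf e_1,\dots,\mathbf x+y\mathbf e_m$ with the progressions \eqref{eq:prog}. The problem for this family is therefore exactly the corners problem in $(\F_p^N)^m$, for which we know of no reasonable bound when $m\ge3$.
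\end{example}

This construction has no counterpart in a perfect field. Let $\tow(x)$ denote a tower of twos of height $\lceil x\rceil$, and let $\log^*$ be the inverse function.

\begin{theorem}\label{thm:all}
Let $q$ be a power of $p$, and let $P_0,\dots,P_m$ be any family over $\F_q$. If $A\subseteq\F_q$ has density $\delta>0$, then \eqref{eq:prog} lies in $A$ for at least $q^2/\tow(C\delta^{-2m-2})$ pairs $(x,y)$. In particular, if $A$ contains no nontrivial progression, then $|A|\le Cq(\log^*q)^{-1/(2m+2)}$.
\end{theorem}

The deepest outside input to the proofs is Mili\'cevi\'c's recent structure theorem for Freiman multihomomorphisms \cite{mil}, stated below as Theorem \ref{thm:mil}. It holds in every characteristic.

\section{Adjoining a free variable}\label{sec:free}

A density increment argument needs many substructures on which the problem looks the same as it did at the start. Subprogressions serve this purpose for homogeneous families \cite{prendiville}, but a general family changes under dilation. We use ring endomorphisms instead, since they preserve every polynomial pattern whose coefficients they fix.

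Let $P_0,\dots,P_m$ be a family over $B$. Let $B_n$ be the $\F_p$-span of all products of at most $n$ coefficients of the family, including the empty product. For a new variable $u$, put
\[
V_n=\{b_1u+\dots+b_nu^n: b_1,\dots,b_n\in B_n\}\subseteq uB[u].
\]
Then $V_nV_{n'}\subseteq V_{n+n'}$, $P_i(V_n)\subseteq V_{dn+1}$, and $\dim_{\F_p}V_n\le(n+1)^{md+1}$.

\begin{definition}
For nonzero $g\in uB[u]$, let $V_n(g)=\{v(g):v\in V_n\}$. A \emph{copy of $V_n$} is a set $x_0+V_n(g)$ with $x_0\in uB[u]$. A subset of $uB[u]$ is \emph{free} if it contains no progression \eqref{eq:prog} with $0\ne y\in uB[u]$. We write $\alpha(n)$ for the largest density of a free subset of $V_n$.
\end{definition}

As $B$ is a domain, a composition of nonconstant polynomials is nonconstant. Hence every progression with $0\neq y\in uB[u]$ is nontrivial, and $v\mapsto x_0+v(g)$ is an injective affine map that sends copies to copies. This map sends the progression with parameters $(v,y)$ to the one with parameters $(x_0+v(g),y(g))$. It follows that
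\begin{equation}\label{eq:hered}
\text{a free set has density at most $\alpha(n)$ on every copy of $V_n$.}
\end{equation}
In particular, $\alpha$ is nonincreasing. Theorems \ref{thm:main} and \ref{thm:ff} will be deduced from the following statement by specializing $u$.

\begin{theorem}\label{thm:free}
For every separable family over $B$ and every $0<\delta\le1$, we have $\alpha(n)<\delta$ whenever $\log n\ge(2/\delta)^C$.
\end{theorem}

The proof has two parts. The count of progressions is controlled by a Gowers norm along a subspace $V_n(g)$, and the obstructions to uniformity on such a subspace are nearly constant on smaller copies. The second part rests on the abundance of copies.

\begin{lemma}\label{lem:cw}
Let $\beta_1,\dots,\beta_J:V_N^s\to\F_p$ be $\F_p$-multilinear forms. If $N\ge(2Jn)^C$, then there is a nonzero $g\in u\F_p[u]$ such that $V_n(g)\subseteq V_N$ and every $\beta_j$ vanishes on $V_n(g)^s$.
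\end{lemma}

\begin{proof}
Put $a=\lfloor N/n\rfloor$ and $g=z_1u+\dots+z_au^a$ with $z\in\F_p^a$. Then $v(g)\in V_N$ for all $v\in V_n$. We need $\beta_j(v_1(g),\dots,v_s(g))=0$ for every $j$ and all $v_1,\dots,v_s$ in a basis of $V_n$. Each of these is a polynomial equation in $z$ of degree at most $sn$, and $z=0$ solves all of them. The sum of the degrees is at most $snJ(\dim V_n)^s<a$. The Chevalley--Warning theorem gives a nonzero solution.
\end{proof}

\section{Box norms and concatenation}\label{sec:box}

Let $G$ be a finite abelian group. Functions are real-valued unless we say otherwise, and inner products and $L^r$ norms use normalized counting measure. For a function $F(x,h)$ of $x\in G$ and $h\in X_1\times\dots\times X_s$, the box seminorm is defined by
\[
\|F\|_\square^{2^s}=\E_x\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^s}F(x,h_1^{\omega_1},\dots,h_s^{\omega_s}).
\]
Say that $b(x,h)$ has \emph{lower order} if it is a product of complex functions bounded by $1$, each independent of some $h_j$. We will use the inequalities
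\begin{equation}\label{eq:gcs}
\Big|\E_{x,h}Fb\Big|\le\|F\|_\square
\qquad\text{and}\qquad
\|Fb\|_\square^{2^s}\le\|F\|_\square .
\end{equation}
The first is the Gowers--Cauchy--Schwarz inequality. The second holds for $|F|\le1$ and real $b$, and follows from the first by fixing $h^1$.

Write $\Delta_hf(x)=f(x)f(x+h)$, iterated when $h$ is a tuple, and $E_Hf(x)=\E_{h\in H}f(x+h)$. For a list $\cH=(H_1,\dots,H_s)$ of subgroups, let $\|f\|_\cH$ be the box seminorm of $f(x+h_1+\dots+h_s)$ with $h_j\in H_j$, and put
\[
[f]_\cH=\|f\|_\cH^{2^s}=\E_{x,h}\Delta_hf(x)=\E_{h_1,\dots,h_{s-1}}\|E_{H_s}\Delta_{h_1,\dots,h_{s-1}}f\|_2^2 .
\]
The seminorm $\|f\|_\cH$ is symmetric in the subgroups and is at least $|\E f|$. It does not decrease when a subgroup is made smaller or the list is extended. We write $\|f\|_{W;s}$ when the list consists of $s$ copies of $W$. Restricting $x$ to a coset $X$ of $W$ gives the Gowers norm $\|f\|_{U^s(X)}$, so $\|f\|_{W;s}^{2^s}$ is the average of $\|f\|_{U^s(X)}^{2^s}$ over the cosets.

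Concatenation theorems originate with Tao and Ziegler \cite{tz}. The following quantitative form is due to Kuca \cite{kuca}; see also \cite{kkl}. We include a proof.

\begin{lemma}\label{lem:concat}
Let $s,k\ge1$. Let $H_1(i),\dots,H_s(i)$ be subgroups of $G$ for each $i$ in a finite set $I$, and let $|f|\le1$. Then, for some $T\le C$,
\[
\Big(\E_{i\in I}[f]_{H_1(i),\dots,H_s(i)}\Big)^C\le\E_{i_1,\dots,i_T\in I}[f]_{\cH(i_1,\dots,i_T)} .
\]
Here the list $\cH$ has at most $C$ entries, each of the form $\sum_{a\in S}H_l(i_a)$ with $|S|\ge k$, and the pairs $(l,S)$ depend only on $s$ and $k$.
\end{lemma}

\begin{proof}
We first show that, for subgroups $H_i$ and lists $\cL_i$ of $r$ subgroups,
\begin{equation}\label{eq:step}
\eps:=\E_i[f]_{\cL_i,H_i}\quad\text{satisfies}\quad\eps^{O_r(1)}\le\E_{i,j}[f]_{\cL_i,\cL_j,H_i+H_j}.
\end{equation}
For $r=0$, Cauchy--Schwarz gives $\eps^2\le\E_{i,j}\langle E_{H_i}f,E_{H_j}f\rangle=\E_{i,j}[f]_{H_i+H_j}$. Suppose $r\ge1$. For $h$ in the product of the groups in $\cL_i$, put $a_{i,h}=E_{H_i}\Delta_hf$. Then
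\[
\eps=\E_xf(x)\E_{i,h}a_{i,h}(x)\prod_{\omega\ne0}f(x+\omega\cdot h).
\]
Apply Cauchy--Schwarz in $x$, which introduces a second pair $(j,h')$. Replace $x$ by $x-\sigma$, where $\sigma$ is the sum of the $2r$ coordinates of $(h,h')$. Every remaining factor $f$ now has lower order, so
\[
\eps^{2\cdot4^r}\le\E_{i,j}\|a_{i,h}(x-\sigma)a_{j,h'}(x-\sigma)\|_\square^{4^r}.
\]
The right side is an average of inner products $\langle A,A'\rangle$. Here $A$ is the product of the $4^r$ factors coming from $a_{i,h}$ and is $H_i$-invariant, while $A'$ is $H_j$-invariant. Thus $\langle A,A'\rangle=\langle E_{H_i+H_j}A,A'\rangle\le\|E_{H_i+H_j}A\|_2$. Squaring gives
\[
\eps^{4^{r+1}}\le\E_{i,j}\|a_{i,h}(x-\sigma-v)\|_\square^{2^{2r+1}},
\]
where $v\in H_i+H_j$ is an additional box variable. The function inside the seminorm is an average of translates in $x$ of $\Delta_hf(x-\sigma-v)$, which is $f(x-\sigma-v)$ times a function of lower order. By the triangle inequality and \eqref{eq:gcs}, the right side is at most $\E_{i,j}\|f\|_{\cL_i,\cL_j,H_i+H_j}$. Jensen's inequality now gives \eqref{eq:step}.

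We prove the case $k=2$ by induction on $s$, in a stronger form. The initial list may contain further \emph{passive} entries $M(i)$, and the final list may then contain entries $M(i_a)$; the constants also depend on the number of passive entries. The case $s=0$ is trivial. For $s\ge1$, apply \eqref{eq:step} with $H_i=H_s(i)$. The new list consists of $H_l(i)$ and $H_l(j)$ for $l<s$, the entry $H_s(i)+H_s(j)$, and the entries $M(i),M(j)$. Fix $j$ and $h\in\prod_{l<s}H_l(j)$. Apply the induction hypothesis in the index $i$ to $\Delta_hf$ and the remaining entries, with all but $H_1(i),\dots,H_{s-1}(i)$ passive, and average over $j,h$ by Jensen's inequality. Each $H_l(j)$ with $l<s$ still occurs just once. Now fix the new indices and apply the induction hypothesis in the index $j$, with all but $H_1(j),\dots,H_{s-1}(j)$ passive. The resulting list has the required form.

Applying the case $k=2$ again, with index set $I^T$, doubles the number of summands in each entry. Repeating this proves the lemma.
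\end{proof}

\section{Controlling polynomial averages}\label{sec:control}

Let $H\le Y$ and $G$ be finite additive subgroups of a commutative $B$-algebra, with $P_i(Y)\subseteq G$ for all $i$. For $f_0,\dots,f_m:G\to[-1,1]$, put
\[
\Lambda(f_0,\dots,f_m)=\E_{x\in G}\E_{y\in Y}\prod_{i=0}^mf_i(x+P_i(y)),\qquad\Lambda(f)=\Lambda(f,\dots,f).
\]
Our aim in this section is the following estimate.

\begin{proposition}\label{prop:control}
There is an integer $s=s(p,m,d)\ge2$ with the following property. Suppose that the family is separable, $0<\eps\le1$, and $N\ge n(2/\eps)^C$. Then there are a subspace $W=V_n(g)$ of $G=V_N$ and a finite subgroup $Y\le uB[u]$ such that $|Y|\ge1/\eps$, $P_i(Y)\subseteq G$ for all $i$, and
\[
|\Lambda(f_0,\dots,f_m)|^C\le\min_i\|f_i\|_{W;s}+\eps
\]
for all $f_0,\dots,f_m:G\to[-1,1]$.
\end{proposition}

We begin with Bergelson's PET induction \cite{pet}, run on the derivational degree as in \cite{ab-low}. For $F\in B[\bh][y]$, let $\dd F$ be the largest base $p$ digit sum of an exponent of $y$ in $F$, with $\dd F=0$ if $F$ does not involve $y$. If $\dd F\ge1$ and $h'$ is a new variable, then Lucas's theorem gives
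\begin{equation}\label{eq:dd}
\dd\big(F(y+h')-F(y)\big)=\dd F-1.
\end{equation}

\begin{lemma}\label{lem:pet}
Fix a family and an index $i$. There are $\ell,r\le C$ and nonzero polynomials $\lambda_1,\dots,\lambda_r$ in $\bh=(h_1,\dots,h_\ell)$ and $y$, additive in $y$, of total degree at most $d$ and with coefficients in $B_1$, such that
\[
|\Lambda(f_0,\dots,f_m)|^C\le\E_{\bh\in H^\ell}[f_i]_{\lambda_1(\bh,Y),\dots,\lambda_r(\bh,Y)}
\]
for all $H,Y,G,f_0,\dots,f_m$ as above. If the family is separable, then every monomial of each $\lambda_j$ has total degree prime to $p$, and each $\lambda_j$ has a monomial of degree $1$ in $y$.
\end{lemma}

\begin{proof}
Call a finite set $\cF\subseteq B[\bh][y]$ a \emph{system} if it contains $0$, the difference of any two distinct members involves $y$, and a member $F_*\ne0$ with maximal $\dd$ is marked. An \emph{average} for $\cF$ is an expression
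\[
\E_{\bh\in H^\ell}\E_{x\in G}\E_{y\in Y}\prod_{F\in\cF}f_{F,\bh}(x+F(\bh,y)),\qquad|f_{F,\bh}|\le1,\quad f_{F_*,\bh}=f_i.
\]
All members of our systems will be $\F_p$-linear combinations of the polynomials $P_j(y+\omega\cdot\bh)$ with $\omega\in\{0,1\}^\ell$, so they take values in $G$. If $j$ maximizes $\dd(P_i-P_j)$, then $\Lambda$ is an average for the system $\{P_l-P_j\}_l$ with $F_*=P_i-P_j$.

Suppose $\dd F_*\ge2$. Remove the factor with $F=0$ by Cauchy--Schwarz, and apply the inequality $|\E_ya(y)|^2\le\E_{h'\in H}\E_ya(y)a(y+h')$. The square of the average is then bounded by a similar expression in the polynomials $F(y)$ and $F(y+h')$, $F\ne0$. By \eqref{eq:dd} and the specialization $h'=0$, two of these have a difference free of $y$ only if they come from the same $F$ and $\dd F=1$. In that case merge the two factors into one, attached to $F(y)$. Let $\cF'$ be the resulting set of polynomials. The factor attached to $F_*(y)$ is still $f_i$, and $|\cF'|\ge2$.

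Choose $Q\in\cF'$ with $\dd Q$ minimal. If all members have the same $\dd$, choose $Q$ to maximize $\dd(F_*-Q)$. In both cases $Q\ne F_*$, and $F_*-Q$ has maximal $\dd$ in $\cF'-Q$. Replacing $x$ by $x-Q$, we obtain an average for the system $\cF'-Q$ with marked member $F_*-Q$.

For $1\le e\le d$, let $w_e$ count the members with $\dd F=e$, up to addition of polynomials with smaller $\dd$. The step just described preserves $w_e$ for $e>\dd Q$ and lowers $w_{\dd Q}$ by one. So $(w_d,\dots,w_1)$ decreases lexicographically, while the size of the system at most doubles. By K\"onig's lemma, we reach $\dd F_*=1$ after $\ell\le C$ steps.

At that point $\mu_F(\bh,y)=F(\bh,y)-F(\bh,0)$ is additive in $y$ for every $F\in\cF$. Let the $\lambda_j$ be the polynomials $\mu_{F_*}-\mu_F$ with $F\ne F_*$. For each such $F$ introduce a variable $y_F\in Y$. Replace $y$ by $y+\sum y_F$ and $x$ by $x-\sum\mu_F(\bh,y_F)$. The factor attached to $F$ is now independent of $y_F$, so \eqref{eq:gcs} and Jensen's inequality give the stated bound.

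Now suppose the family is separable, and let $\lambda=\mu_{F_*}-\mu_F$. Write $F_*-F=\sum_\omega Q_\omega(y+\omega\cdot\bh)$, with each $Q_\omega$ in the $\F_p$-span of the family. Its coefficient of $\bh^{\mathbf a}y^b$ is
\[
\frac{(b+|\mathbf a|)!}{b!\,a_1!\cdots a_\ell!}\sum_{\omega:\ \operatorname{supp}\omega\supseteq\operatorname{supp}\mathbf a}\big(\text{coefficient of $y^{b+|\mathbf a|}$ in $Q_\omega$}\big).
\]
This vanishes when $p\mid b+|\mathbf a|$. The multinomial coefficient is nonzero modulo $p$ exactly when $b,a_1,\dots,a_\ell$ add without carries in base $p$. Take a monomial $\bh^{\mathbf a}y^{p^e}$ of $\lambda$. If $e\ge1$, then some $a_l$ is prime to $p$. Replacing $(a_l,p^e)$ by $(a_l-1+p^e,1)$ preserves the total degree, the support of $\mathbf a$, and the absence of carries. So $\lambda$ has a monomial of degree $1$ in $y$.
\end{proof}

The image of an additive polynomial such as $h^py+hy^p$ need not contain a nonzero ideal. The next lemma is our use of the idea from \cite{ab}: when the differences are $p^e$th powers, a bounded sum of such images generically does. Let $\rho$ be the largest power of $p$ not exceeding $d$, and let $\bw^\rho$ denote the coordinatewise power.

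\begin{lemma}\label{lem:ideal}
Let $\lambda$ be one of the polynomials given by Lemma \ref{lem:pet} for a separable family, and let $k$ be its number of monomials. There are $0\ne b_\lambda\in B_1$ and polynomials $D\ne0,c_1,\dots,c_k$ over $\F_p$ in the $\ell$-tuples $\bw_1,\dots,\bw_k$, of degree at most $C$, such that identically
\[
\sum_{j=1}^k\lambda(\bw_j^\rho,c_jz)=b_\lambda Dz.
\]
\end{lemma}

\begin{proof}
Write $\lambda=\sum_{\nu=1}^kb_\nu\bh^{\mathbf a_\nu}y^{q_\nu}$, where each $q_\nu\le\rho$ is a power of $p$ and $q_1=1$. With $\gamma_\nu=\rho\mathbf a_\nu/q_\nu$, we have
\[
\lambda(\bw^\rho,y)=\sum_\nu b_\nu(\bw^{\gamma_\nu}y)^{q_\nu}.
\]
The $\gamma_\nu$ are distinct. Otherwise one monomial of $\lambda$ would be the $p^e$th power of another with $e\ge1$, and its total degree would be divisible by $p$. Hence $D=\det(\bw_j^{\gamma_\nu})_{\nu,j}$ is a nonzero polynomial. Let $c_1,\dots,c_k$ be the cofactors of the first row. Then $\sum_j\bw_j^{\gamma_\nu}c_j$ equals $D$ for $\nu=1$ and $0$ otherwise. Since $x\mapsto x^{q_\nu}$ is additive, the identity holds with $b_\lambda=b_1$.
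\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:control}]
Let $U$ be the set of elements of $u\F_p[u]$ of degree at most $a$, where $a$ is the least integer with $p^a\ge C_1/\eps$ and $C_1$ is a large constant. Put $H=\{w^\rho:w\in U\}$, a subgroup in bijection with $U$. When $\bw_1,\dots,\bw_k\in U^\ell$, the values of $D,c_1,\dots,c_k$ in Lemma \ref{lem:ideal} lie in $\F_p[u]$ and have degree at most $C_2a$, for a constant $C_2$.

Let $\Theta$ be the product of all nonzero elements of $\F_p[u]$ of degree at most $C_2a$, so that $\deg\Theta\le(2/\eps)^C$. Let $b\in B_C$ be the product of the $b_\lambda$ over all the polynomials $\lambda$ arising for all $i$. Put $g=bu\Theta$ and $W=V_n(g)$. Whenever the value of $D$ is nonzero, an element $\sum_lb_l'g^l$ of $W$ can be written as $b_\lambda Dz$ with
\[
z=\frac b{b_\lambda}\cdot u\cdot\frac\Theta D\sum_{l=1}^nb_l'g^{l-1}.
\]
We can therefore choose $M\le n(2/\eps)^C$ so that $Y=V_M$ contains $H$, $W$, and all the products $c_jz$. The hypothesis on $N$ gives $P_i(Y)\subseteq V_N$. By Lemma \ref{lem:ideal},
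\begin{equation}\label{eq:contain}
W\subseteq\sum_{j=1}^k\lambda(\bw_j^\rho,Y)\qquad\text{whenever }D(\bw_1,\dots,\bw_k)\ne0.
\end{equation}
By the Schwartz--Zippel lemma, $D$ vanishes on a proportion at most $C/|U|$ of the tuples.

Apply Lemma \ref{lem:pet} and then Lemma \ref{lem:concat}, with $I=H^\ell$ and with $k$ the largest number of monomials in any $\lambda$. This bounds $|\Lambda|^C$ by an average of terms $[f_i]_\cH$, where the lists have length at most some $s=s(p,m,d)\ge2$. By \eqref{eq:contain} and the choice of $C_1$, outside a proportion $\eps$ of the terms every entry of $\cH$ contains $W$. For those terms, $[f_i]_\cH\le\|f_i\|_\cH\le\|f_i\|_{W;s}$.
\end{proof}

\section{Partitions into copies and dense models}\label{sec:partition}

Separability is not used in this section. Let $V$ be a finite-dimensional vector space over $\F_p$. A map defined on a subset of $V^k$ is a \emph{Freiman multihomomorphism} if it respects additive quadruples in each variable when the other variables are fixed.

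\begin{theorem}[{\cite[Theorem 4]{mil}}]\label{thm:mil}
Let $V'$ be a finite-dimensional vector space over $\F_p$, let $S\subseteq V^k$ have density $\eps>0$, and let $\phi:S\to V'$ be a Freiman multihomomorphism. Then $\phi$ agrees with a multiaffine map $V^k\to V'$ on at least $|V|^k/L(\eps)$ points of $S$.
\end{theorem}

We need the following consequence, which is deduced as in Gowers and Mili\'cevi\'c \cite{gm}. Write $e_p(a)=e^{2\pi ia/p}$.

\begin{lemma}\label{lem:inverse}
Let $s\ge1$ and $f:V\to[-1,1]$, with $\|f\|_{U^{s+1}(V)}\ge\eps$. Then there is a multiaffine $\beta:V^s\to\F_p$ such that $\operatorname{Re}\E_{x\in V,\,h\in V^s}e_p(\beta(h))\Delta_hf(x)\ge1/L(\eps)$.
\end{lemma}

\begin{proof}
We have $\|f\|_{U^{s+1}}^{2^{s+1}}=\E_{h\in V^{s-1}}\|\Delta_hf\|_{U^2}^4$. So there are a set $S\subseteq V^{s-1}$ of density at least $(\eps/2)^C$ and a map $\phi:S\to V^*$ with $|\widehat{\Delta_hf}(\phi(h))|\ge(\eps/2)^C$ on $S$.

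We recall the standard step in the $U^3$ inverse theorem. Suppose that $|f'|\le1$ and that $|\widehat{\Delta_af'}(\psi(a))|\ge\sigma$ for all $a$ in a subset of $V$ of density at least $\sigma$. Then $\psi$ agrees with an affine map on a further subset of density at least $(\sigma/2)^C$. This is \cite[Section 5]{gt-u3} combined with the polynomial Freiman--Ruzsa theorem \cite{ggmt}.

Apply this in each of the $s-1$ coordinates in turn, on every line where the current set has at least half its average density, and discard the other lines. We are left with a subset of $S$ of density at least $(\eps/2)^C$ on which $\phi$ is a Freiman multihomomorphism. Theorem \ref{thm:mil} gives a multiaffine $\Phi:V^{s-1}\to V^*$ with $\E_h|\widehat{\Delta_hf}(\Phi(h))|^2\ge1/L(\eps)$. (For $s=1$, take $\Phi=\phi$.) Expanding the square proves the lemma with $\beta(h,h_s)=-\Phi(h)(h_s)$.
\end{proof}

\begin{definition}
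A function $\phi$ on an affine space $X$ is \emph{$s$-structured} if $|\langle f,\phi\rangle|\le\|f\|_{U^s(X)}$ for every function $f$ on $X$. A \emph{basic function of order $s$} on $V$ is a function
\[
\Psi(x)=\operatorname{Re}\E_{h\in V^s}e_p(\beta(h))\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f(x+\omega\cdot h),
\]
where $|f|\le1$ and $\beta$ is multiaffine. Its \emph{form} is the $s$-linear part $\beta^\circ$ of $\beta$.
\end{definition}

A $1$-structured function is orthogonal to every function of mean zero, so it is constant.

\begin{lemma}\label{lem:basic}
Let $s\ge1$.
\begin{enumerate}
\item Every $(s+1)$-structured function on $V$ is within $\eps$ in $L^1$ of a sum $\sum_la_l\Psi_l$ of at most $L(\eps)$ basic functions of order $s$, with $\sum_l|a_l|\le L(\eps)$.
\item If the form of a basic function $\Psi$ of order $s$ vanishes on $W^s$ for a subspace $W$, then $\Psi$ is $s$-structured on every coset of $W$.
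\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\phi$ be $(s+1)$-structured. Let $\mathcal D$ be the convex hull of the basic functions of order $s$ and their negatives; it is compact. By Lemma \ref{lem:inverse}, with $L=L(\eps/2)$, every $f$ with $|f|\le1$ satisfies
\[
\langle f,\phi\rangle\le\|f\|_{U^{s+1}}\le\eps/2+L\max_{\psi\in\mathcal D}\langle f,\psi\rangle.
\]
The minimax theorem gives $\psi\in\mathcal D$ with $\|\phi-L\psi\|_1\le\eps/2$. Take $M=\lceil4L^2/\eps^2\rceil$ independent samples from the convex combination defining $\psi$. Their mean has expected $L^2$ distance at most $M^{-1/2}\le\eps/(2L)$ from $\psi$, so some choice of samples gives the required sum.

(2) Let $f'$ be a function on a coset $X$ of $W$. In $\langle f',\Psi\rangle$, replace $h$ by $h+w$, average over $w\in W^s$, and fix $h$. Since $\beta^\circ(w)=0$, the function $w\mapsto\beta(h+w)$ is a sum of terms each independent of some $w_j$. After replacing $x$ by $x-w_1-\dots-w_s$, every factor $f$ is also independent of some $w_j$. So \eqref{eq:gcs} bounds the average by $\|f'\|_{U^s(X)}$.
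\end{proof}

\begin{proposition}\label{prop:partition}
Let $\phi_1,\dots,\phi_J$ be $s$-structured on a copy $X$ of $V_N$, where $N\ge(2Jn)^CL(\eps)$. Then $X$ has a partition into copies of $V_n$ such that each $\phi_j$ is within $\eps$ in $L^1(X)$ of a function that is constant on the cells.
\end{proposition}

\begin{proof}
We may assume $X=V_N$, and we induct on $s$. For $s=1$, use the cosets of $V_n$. Suppose the result holds for $s$, and let the $\phi_j$ be $(s+1)$-structured. By Lemma \ref{lem:basic}(1), approximate each within $\eps/2$ by a combination of at most $L=L(\eps)$ basic functions of order $s$, with coefficients of total absolute value at most $L$. Let $n'\le(2Jn)^CL(\eps)$ be large enough for the case $s$, with $JL$ functions and accuracy $\eps/(2L)$.

By Lemma \ref{lem:cw}, the forms of all these basic functions vanish on some subspace $V_{n'}(g)\subseteq V_N$. By Lemma \ref{lem:basic}(2), the basic functions are $s$-structured on every coset of $V_{n'}(g)$. Each coset is a copy of $V_{n'}$, and we partition it by the induction hypothesis. The total error for each $\phi_j$ is at most $\eps/2+L\cdot\eps/(2L)=\eps$.
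\end{proof}

We now obtain a dense model by the duality argument of \cite{gowers-hb,rttv}.

\begin{proposition}\label{prop:model}
Let $s\ge2$, and let $X$ be a copy of $V_N$ with $N\ge(2n)^CL(\eps)$. Suppose that $f:X\to[0,1]$ has mean at most $\alpha$ on every copy of $V_n$ inside $X$. Then there is $\tilde f:X\to[0,\alpha]$ with $\|f-\tilde f\|_{U^s(X)}\le\eps$.
\end{proposition}

\begin{proof}
The $s$-structured functions form the unit ball of the norm dual to $U^s(X)$. By the minimax theorem, it suffices to find, for each $s$-structured $\phi$, a function $\tilde f:X\to[0,\alpha]$ with $\langle f-\tilde f,\phi\rangle\le\eps$. Proposition \ref{prop:partition} gives a partition and a function $\psi$, constant on its cells, with $\|\phi-\psi\|_1\le\eps$. Let $\tilde f$ be the average of $f$ on each cell. Then $0\le\tilde f\le\alpha$ and $\langle f-\tilde f,\phi\rangle=\langle f-\tilde f,\phi-\psi\rangle\le\eps$.
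\end{proof}

\section{Bounds for separable progressions}\label{sec:sep}

Here we prove Theorems \ref{thm:free}, \ref{thm:main}, and \ref{thm:ff}. Because all the obstructions are removed at once, each step changes the density by a constant factor. This is the strategy of Heath-Brown and Szemer\'edi, used for longer arithmetic progressions in \cite{gt-r4,lss}.

\begin{proof}[Proof of Theorem \ref{thm:free}]
Put $\theta=1/(4(m+1))$. We claim that
\begin{equation}\label{eq:increment}
\alpha(N)\le(1-\theta)\alpha(n)\qquad\text{whenever }N\ge(2n)^CL(\alpha(n)).
\end{equation}
Write $\alpha=\alpha(n)$ and $\eps=(\alpha/2)^{C_1}$ for a large constant $C_1$. Take $s$ from Proposition \ref{prop:control}. Let $n'\le(2n)^CL(\eps)$ be large enough that Proposition \ref{prop:model} applies to copies of $V_{n'}$. Proposition \ref{prop:control}, with $n'$ in place of $n$, provides $W=V_{n'}(g)\subseteq V_N$ and $Y$.

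Suppose that $A\subseteq V_N$ is free and has density greater than $(1-\theta)\alpha$. By \eqref{eq:hered}, Proposition \ref{prop:model} applies to $\ind_A$ on every coset of $W$. This gives $\tilde f:V_N\to[0,\alpha]$ with $\|\ind_A-\tilde f\|_{W;s}\le\eps$. Only $y=0$ contributes to $\Lambda(\ind_A)$, so $\Lambda(\ind_A)\le1/|Y|\le\eps$. Replacing $\ind_A$ by $\tilde f$ one factor at a time, we get
\begin{equation}\label{eq:upper}
\Lambda(\tilde f)\le\eps+(m+1)(2\eps)^{1/C}.
\end{equation}
On the other hand, $\E\tilde f\ge(1-\theta)\alpha-\eps\ge(1-2\theta)\alpha$. Each point $x+P_i(y)$ is uniformly distributed in $V_N$, and $\prod_ia_i\ge1-\sum_i(1-a_i)$ for $a_i\in[0,1]$. Applying this to $\tilde f/\alpha$ gives
\[
\Lambda(\tilde f)\ge\alpha^{m+1}\big(1-2(m+1)\theta\big)=\alpha^{m+1}/2.
\]
For large $C_1$ this contradicts \eqref{eq:upper}, and \eqref{eq:increment} follows.

Now put $n_0=1$ and $n_{j+1}=\lceil(2n_j)^CL(\delta)\rceil$. As long as $\alpha(n_j)\ge\delta$, we have $\alpha(n_{j+1})\le(1-\theta)\alpha(n_j)$. Hence $\alpha(n_j)<\delta$ for some $j\le C\log(2/\delta)$. For this $j$, we have $\log n_j\le C^j\log L(\delta)\le(2/\delta)^C$. The theorem follows because $\alpha$ is nonincreasing.
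\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $B=\mO_K$. Multiplication by a coefficient of the family raises the degrees of the coordinates by a bounded amount. So there is an integer $D$, depending on the basis and the family, with $B_n\subseteq\Omega_{Dn}$ for all $n\ge1$. Evaluation at $u=t^{Dn}$ is then injective on $V_n$ and maps it into $\Omega_{Dn(n+1)}$.

We may assume that $N$ is large. Let $n$ be maximal with $Dn(n+1)\le N$. For each $x_0\in\Omega_N$, the set $\{v\in V_n:x_0+v(t^{Dn})\in A\}$ is free, because evaluation is a $B$-algebra homomorphism that keeps the terms of a progression in $V_n$ distinct. Averaging over $x_0$ gives $|A|/|\Omega_N|\le\alpha(n)\le C(\log n)^{-c}$. Finally, $\log n\gg\log N\gg\log\log|\Omega_N|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ff}]
We use Varnavides's averaging argument. Take $B=\F_q$, and choose $n$ with $\alpha(n)<\delta/2$ and $\log n\le(2/\delta)^C$. For at least $\delta q^2/2$ pairs $(x_0,z)\in\F_q^2$, the set $\{v\in V_n:x_0+v(z)\in A\}$ has density at least $\delta/2$. It then contains a progression with parameters $(v,y)$, where $0\ne y\in uB[u]$.

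Since $P_1(y)\in V_n$, we have $\deg y\le n$, and there are at most $d|V_n|^2$ possible pairs $(v,y)$. For each of them, the map $(x_0,z)\mapsto(x_0+v(z),y(z))$ is at most $n$-to-one. So $A$ contains at least $\delta q^2/(2dn|V_n|^2)$ progressions. This gives the stated count, as $\log|V_n|\le(2n)^C$. The last assertion follows because at most $d(m+1)^2q$ pairs give trivial progressions.
\end{proof}

\section{Arbitrary progressions in finite fields}\label{sec:all}

Without separability, Proposition \ref{prop:control} is not available. In a finite field, however, the image of a nonzero additive polynomial has bounded index. This suffices for a regularity argument in the style of \cite{gt-reg}, with Proposition \ref{prop:partition} in place of a counting lemma.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $B=G=Y=H=\F_q$ in Lemma \ref{lem:pet}. Outside a proportion $C/q$ of the tuples $\bh$, every $\lambda_j(\bh,\cdot)$ is a nonzero polynomial of degree at most $d$, so its image has index at most $d$. For a list $\cH$ of $r$ such subgroups and $|f|\le1$, we have $[f]_\cH\le d^r\E_{h\in\F_q^r}|\E_x\Delta_hf(x)|\le d^r\|f\|_{U^{r+1}}$. Hence, for some $2\le s\le C$,
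\begin{equation}\label{eq:global}
|\Lambda(f_0,\dots,f_m)|^C\le C\min_i\|f_i\|_{U^s(\F_q)}+C/q.
\end{equation}
Put $\eps=(\delta/2)^{m+1}/(3m+4)$. For $0<\eta\le\eps$, let $f_\eta$ be the function of least $L^2$ norm in the intersection of the cube $[0,1]^{\F_q}$ with the ball $\{f:\|\ind_A-f\|_{U^s}\le\eta\}$.

\emph{Step 1: the structure of $f_\eta$.} The cube meets the interior of the ball, so the normal cone of the intersection at $f_\eta$ is the sum of the two normal cones \cite[Section 23]{rockafellar}. By minimality, $-f_\eta=\psi-\phi$, where $\psi$ is normal to the cube and $-\phi$ is normal to the ball at $f_\eta$. The first condition says that $f_\eta$ is the truncation of $\phi$ to $[0,1]$. The second gives, for $\|f\|_{U^s}\le1$,
\[
\eta\langle\phi,f\rangle\le\langle\phi,\ind_A-f_\eta\rangle\le\langle f_\eta,\ind_A-f_\eta\rangle\le1.
\]
So $\eta\phi$ is $s$-structured on $\F_q$.

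\emph{Step 2: partitions of $\F_q$.} Let $N\le L(\eta)$ be large enough for Proposition \ref{prop:partition} with $J=1$, $n=d$, and accuracy $\eps^2\eta$. Assume $q\ge2N|V_N|$. Then evaluation at $z$ is injective on $V_N$ for at least half of all $z\in\F_q$. Fix such a $z$, and let $W$ be the image of $V_N$.

For a coset $X$ of $W$, let $\kappa_X$ be the maximum of $\langle f,\eta\phi\rangle$, taken on $X$, over all $f$ with $\|f\|_{U^s(X)}\le1$. Gluing the maximizers into one function $f$ shows that $\E_X\kappa_X\le\|f\|_{U^s(\F_q)}\le\|f\|_{W;s}\le1$. Thus $\eps\eta\phi$ is $s$-structured on all but a proportion $\eps$ of the cosets. Identify each coset with $V_N$. Partition these cosets by Proposition \ref{prop:partition}, and partition the exceptional ones into cosets of $V_d$.

Truncation is $1$-Lipschitz, so we obtain $\bar f:\F_q\to[0,1]$, constant on cells, with $\|f_\eta-\bar f\|_1\le2\eps$. The cell containing $x$ is a coset of $\{v(w):v\in V_d\}$, where $w=w(x)$ depends only on the cell and equals $g(z)$ for some $0\ne g\in V_N$. Since $P_i(u)\in V_d$, each map $x\mapsto x+P_i(w(x))$ permutes every cell.

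\emph{Step 3: counting.} Let $f:\F_q\to[0,1]$ satisfy $\|f-f_\eta\|_1\le\eps$. We have $\E\bar f\ge\delta-3\eps\ge\delta/2$, so
\[
\E_x\prod_{i=0}^mf\big(x+P_i(w(x))\big)\ge\E\bar f^{\,m+1}-3(m+1)\eps\ge\eps.
\]
Sum over the possible $g$ and average over $z$. Each map $z\mapsto g(z)$ is at most $N$-to-one, so
\begin{equation}\label{eq:lower}
\frac\eps2\le\sum_{0\ne g\in V_N}\E_{x,z}\prod_{i=0}^mf\big(x+P_i(g(z))\big)\le N|V_N|\,\Lambda(f).
\end{equation}
In particular, $\Lambda(f)\ge1/\exp\exp(C/\eta)$.

\emph{Step 4: choosing the scale.} Put $\eta_0=\eps$ and $\eta_{j+1}=1/\exp\exp(C_1/\eta_j)$ for a large constant $C_1$. By minimality, $\|f_{\eta_{j+1}}-f_{\eta_j}\|_2^2\le\|f_{\eta_{j+1}}\|_2^2-\|f_{\eta_j}\|_2^2$. So $\|f_{\eta_{j+1}}-f_{\eta_j}\|_2\le\eps$ for some $j\le\eps^{-2}$.

If $q\ge1/\eta_{j+1}$, then \eqref{eq:lower} applies with $\eta=\eta_j$ and $f=f_{\eta_{j+1}}$. By \eqref{eq:global}, $|\Lambda(\ind_A)-\Lambda(f)|\le C\eta_{j+1}^c$, and hence $\Lambda(\ind_A)\ge\eta_{j+1}$. If $q<1/\eta_{j+1}$, then the terms with $y=0$ already give $\Lambda(\ind_A)\ge\delta\eta_{j+1}$. In both cases $\Lambda(\ind_A)\ge1/\tow(C\delta^{-2m-2})$. The last assertion follows as in Theorem \ref{thm:ff}.
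\end{proof}

\section{Open problems}\label{sec:open}

\subsection{Inseparable progressions in finite fields}
The obstruction of Example \ref{eg:corners} is absent from finite fields, so we see no reason for the tower in Theorem \ref{thm:all}.

\begin{question}
Does the conclusion of Theorem \ref{thm:ff} hold for every family over $\F_q$?
\end{question}

\subsection{A weaker hypothesis in function fields}
Separability was used to find an ideal inside sums of images of additive polynomials. This suggests the following condition, which excludes Example \ref{eg:corners}.

\begin{question}
Does Theorem \ref{thm:main} hold whenever, for all $i\ne j$, the additive group generated by the values of $P_i-P_j$ contains a nonzero ideal of $\mO_K$?
\end{question}

\end{document}
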